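# Pro-$p$ and metabelian sections of arithmetic fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that over every number field, and for every prime $p$, there are infinitely many proper hyperbolic curves which have a rational point of infinite order and all of whose *geometrically pro-$p$* sections arise from rational points. In the opposite direction, we exhibit curves *without rational points*, over number fields and over $p$-adic local fields, whose *geometrically metabelian* arithmetic fundamental group has a section.

## §0. Introduction/Statement of the Main Results

According to Grothendieck's section conjecture, the rational points of a proper hyperbolic curve over a number field correspond to the sections of its arithmetic fundamental group. A proof of the $p$-adic analogue was recently announced in [OpenAI]. It yields the conjecture for those curves whose rational points are known to be cut out by finite descent (cf. [Stoll]). One may ask which *quotients* of the fundamental group still detect rational points.

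Hoshi showed that the geometrically pro-$p$ quotient can have non-geometric sections over a number field, and even infinitely many classes of sections (cf. [Hoshi]). On the other hand, the pro-$p$ form of the conjecture holds for generic pointed curves of genus at least $3$, and for $p=2$ over certain other function fields (cf. [Luo-Watanabe], [Luo-Watanabe1]). We have found no example in the literature of a curve *over a number field*, *with a rational point*, for which it holds. We construct such curves for every number field and every $p$, with the rational point of infinite order in the jacobian.

Metabelian quotients suffice in the birational $p$-adic setting and in the real setting (cf. [Pop], [Wickelgren]). For proper $p$-adic curves with a rational point, non-geometric geometrically metabelian sections were constructed in [Saïdi]. We show that this quotient does not even detect the *existence* of a rational point. For the geometrically abelian quotient this is known (cf. [Harari-Szamuely]).

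We use the following notations.

• Let $X$ be a proper, smooth, geometrically connected curve of genus $g\ge2$ over a field $k$ of characteristic $0$, with absolute Galois group $G_k$. Replacing the kernel of $\pi_1(X)\twoheadrightarrow G_k$ by its maximal pro-$p$ (resp. metabelian) quotient gives the **geometrically pro-$p$** (resp. **geometrically metabelian**) fundamental group.

• We write $\operatorname{Sect}^{(p)}(X/k)$ for the set of continuous sections of the geometrically pro-$p$ fundamental group over $G_k$, modulo conjugation by the geometric part. We say that $X$ **satisfies the pro-$p$ section conjecture** if $X(k)\to\operatorname{Sect}^{(p)}(X/k)$ is bijective. Over a number field this map is injective (cf. [Mochizuki], Theorem C).

• A point $x\in X(k)$ has **infinite order** if the class of $(2g-2)x-K_X$ has infinite order in the jacobian.

• Let $a=(a_0,\dots,a_r)\in k^{r+1}$ have distinct coordinates, and put $\varphi_i=(t-a_i)/(a_0-a_i)$. We denote by $Y_a\subset\mathbb P^{r-1}$ the **generalised Fermat curve**
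$$(y_1^p:\dots:y_r^p)=(\varphi_1(t):\dots:\varphi_r(t)),\qquad t\in\mathbb P^1 .$$
It is smooth, with $2g-2=p^{r-2}((p-1)r-2p)$. It contains the point $o=(1:\dots:1)$, which lies above $t=a_0$.

**Theorem A.** *Let $K$ be a number field, $p$ a prime, and $r\ge24$ an even integer. Let $\Sigma$ be a finite set of finite places of $K$, and let $\Omega_v\subset K_v^{r+1}$ be non-empty and open for $v\in\Sigma$. Then there exists $a\in K^{r+1}$ with distinct coordinates, lying in every $\Omega_v$, such that the following hold.*

*(i) The curve $Y_a$ **satisfies the pro-$p$ section conjecture**, and $Y_a(K)=\{(\zeta_1:\dots:\zeta_r):\zeta_i\in\mu_p(K)\}$.*

*(ii) The point $o$ has infinite order.*

These $a$ are Zariski dense. Since $\operatorname{Aut}(Y_{a,\overline K})$ is finite, $Y_{a,\overline K}$ determines $(\mathbb P^1;a_1,\dots,a_r)$ up to finitely many possibilities. This gives the following.

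**Corollary B.** *For every $K$ and $p$, infinitely many pairwise geometrically non-isomorphic curves over $K$ have a rational point of infinite order and satisfy the pro-$p$ section conjecture. If $\mu_p\not\subset K$, they can be chosen to have **exactly one** class of pro-$p$ sections.*

**Theorem C.** *Let $k$ be a number field or a $p$-adic local field. There exists a proper hyperbolic curve $X/k$ with $X(k)=\emptyset$ whose geometrically metabelian fundamental group **has a section**.*

We prove Theorem A by comparing a section with that of $o$ along the Zassenhaus filtration. The cup product obstruction we use goes back to [Ellenberg], and was applied to generic curves in [Hain]. Our local arguments adapt the weight and fixed point arguments of [Stix] and [Pop-Stix]. Primes with prescribed linking numbers appear in [Labute]. The idea of controlling a descent through prime values of linear forms is taken from [Koymans-Pagano] and [Zywina]. For $K\ne\mathbb Q$ this step relies on the preprint [Kai]. The $p$-adic section conjecture is not used.

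## §1. Proof of Theorem A

Put $F=K(\mu_p)$ and $\Gamma=\operatorname{Gal}(F/K)$. We fix a primitive $p$-th root of unity $\zeta$, and identify $\operatorname{Hom}(G_F,\mathbb F_p)$ with $F^\times/p$. Let
$$\Delta=\langle x_1,\dots,x_r\mid x_i^p=x_1\cdots x_r=1\rangle$$
be the Galois group of the maximal pro-$p$ cover of $\mathbb P^1_{\overline K}$ which is ramified only over $a_1,\dots,a_r$, with indices dividing $p$. We normalise the inertia generators $x_i$ by $\zeta$. Let $\Pi$ be the Galois group of this cover over $\mathbb P^1_K$. A point $\tilde o$ above $o$ defines a section $s_0:G_K\to\Pi$, through which $G_K$ acts on $\Delta$.

Let $\mathfrak m$ be the augmentation ideal of $\Lambda=\mathbb F_p[[\Delta]]$, and put $\Delta_n=\Delta\cap(1+\mathfrak m^n)$. Then $\Delta_2$ is the Frattini subgroup, and $\Delta_2\,s_0(G_K)$ is the geometrically pro-$p$ fundamental group of $Y_a$.

**Proposition 1.1.** *There exists $a\in K^{r+1}$ with distinct coordinates, lying in every $\Omega_v$, with the following property. If $n\ge2$, then every section $s:G_F\to\Pi$ with $s\equiv s_0\bmod\Delta_n$ has a $\Delta_{n-1}$-conjugate which is congruent to $s_0$ modulo $\Delta_{n+1}$.*

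We first deduce Theorem A. A pro-$p$ section $s$ of $Y_a$ is congruent to $s_0$ modulo $\Delta_2$. By induction and passage to the limit, a $\Delta$-conjugate of $s$ agrees with $s_0$ on $G_F$. The remaining difference is a cocycle of $\Gamma$ in the pro-$p$ group $\Delta^{G_F}$, and it is a coboundary because $p\nmid|\Gamma|$. Hence $s$ is the section attached to $\gamma\tilde o$ for some $\gamma\in\Delta$. The image of $\gamma\tilde o$ in $Y_a$ is then a $K$-point above $a_0$ which gives rise to $s$. Together with injectivity, this proves (i).

For generic $a$, the point $o$ is the generic point of a curve defined over $\overline{K(a_1,\dots,a_r)}$, so it has infinite order. By Néron's specialisation theorem, (ii) holds outside a thin set (cf. [Serre], §11.1). A thin set is not dense in $\prod_{v\in\Sigma'}K_v^{r+1}$ for some finite $\Sigma'$ disjoint from $\Sigma$ and from the infinite places (cf. [Serre1], Theorem 3.5.3). So we obtain (ii) by enlarging $\Sigma$.

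It remains to prove Proposition 1.1.

### The graded algebra

Put $A=\bigoplus\mathfrak m^n/\mathfrak m^{n+1}$ and $L=\bigoplus L_n$, where $L_n=\Delta_n/\Delta_{n+1}$. The restricted Lie algebra $L$ is generated by $L_1$, and $A$ is its restricted enveloping algebra (cf. [Quillen]). In particular $L$ is the set of primitive elements of $A$. The classes $e_i\in L_1$ of the $x_i$ are non-zero and satisfy $e_i^p=0$ and $\sum e_i=0$.

Write $e=e_r$, $\partial=[e,\cdot]$ and $g_i=(-1)^ie_i-e$. We call **letters** the elements $\partial^kg_i$ with $1\le i\le r-2$ and $0\le k\le p-2$. Put $\xi=g_{r-2}$ and $\eta=\partial^{p-2}g_{r-3}$. A word in the letters is **reduced** if it does not contain $\xi\eta$.

**Lemma 1.2.** *The reduced words form a basis of the subalgebra $R\subset A$ generated by the letters, and $L=\mathbb F_pe\oplus(L\cap R)$.*

*Proof.* Let $g=g_i$, and let $m_g$ denote left multiplication by $g$. The operator $\partial+m_g$ is left multiplication by $\pm e_i$ minus right multiplication by $e$, so its $p$-th power is zero. Applying this power to $1$ gives
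$$\partial^{p-1}g=-\Theta(g).$$
Here $\Theta(g)$ is a universal non-commutative polynomial in $g,\dots,\partial^{p-2}g$ without constant or linear terms. Its quadratic part is $\sum_{k=0}^{p-2}\partial^k(g\,\partial^{p-2-k}g)$, in which $g\,\partial^{p-2}g$ has coefficient $-1$.

The relation $\sum e_i=0$ reads $g_{r-1}=\sum_{i\le r-2}(-1)^ig_i$. It follows that $R$ contains all $g_i$ and is stable under $\partial$, so $A=\sum_{k<p}Re^k$. Moreover $\mathbb F_pe+(L\cap R)$ is a restricted subalgebra containing $L_1$, hence equals $L$. Applying $\partial^{p-1}$ to the expression for $g_{r-1}$ gives
$$\Theta\Big(\sum_{i\le r-2}(-1)^ig_i\Big)-\sum_{i\le r-2}(-1)^i\Theta(g_i)=0 .$$
In this relation $\xi\eta$ has coefficient $\pm1$, and $\xi\xi$ does not occur. Order the words of a given degree so that shorter words are larger, and words of equal length are compared lexicographically, with $\xi>\eta>$ the other letters. Then $\xi\eta$ is the leading word, so the reduced words span $R$.

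Let $\mathcal H(z)$ be the Hilbert series of $A$. Put $\beta=1+z+\dots+z^{p-1}$ and $Q=1+z-r(1-1/\beta)$. Counting the products of a reduced word and some $e^k$ with $k<p$ gives, coefficientwise,
$$\mathcal H\le\frac{\beta}{1-(r-2)(\beta-1)+z^p}=\frac1Q .$$
It suffices to prove equality. The presentation of $\Delta$ gives an exact sequence $\Lambda\to\bigoplus_i\Lambda(x_i-1)\to\mathfrak m\to0$. Tensoring with $\Lambda/\mathfrak m^n$, we find
$$\dim\mathfrak m/\mathfrak m^{n+1}\ \ge\ \sum_i\sum_{k\le n}\dim(Ae_i)_k-\dim\Lambda/\mathfrak m^n .$$
By the restricted Poincaré–Birkhoff–Witt theorem, $Ae_i$ has Hilbert series $\mathcal H\,(1-1/\beta)$. Hence $(\mathcal HQ-1)/(1-z)$ has non-negative coefficients. If $\mathcal H\ne1/Q$, its first non-zero coefficient would be negative. ∎

(The series $1/Q$ also occurs for preprojective algebras of star-shaped quivers, cf. [Etingof-Eu].)

For $1\le j\le5$, we call $B_j=\{4j-3,\dots,4j\}$ a **block**, and put
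$$f_j=\sum_{i\in B_j}e_i=\sum_{i\in B_j}(-1)^ig_i .$$
Let $W$ be the span of the $f_j$. A **type** is a non-empty union $I$ of blocks, which we identify with the element $\sum_{i\in I}e_i$ of $W$. Any two distinct types are part of a basis of $W$ consisting of types.

Since $r\ge24$, neither $\xi$ nor $\eta$ is among $g_1,\dots,g_{20}$. After a linear substitution, any independent elements $h_1,\dots,h_m\in W$ may therefore be taken as letters. They generate a free associative algebra $A(h_1,\dots,h_m)$. Setting some $h_i$ equal to $0$ is an endomorphism of this Hopf algebra, so it preserves its intersection with $L$.

Fix $n\ge2$. For $0\ne h\in W$, put
$$P(h)=L_n\cap\mathbb F_ph^n,\qquad V(h)=[h,L_{n-1}]+P(h).$$

**Lemma 1.3.** *Let $h_1,\dots,h_m\in W$ be independent, and $A'=A(h_1,\dots,h_m)$.*

*(i) If $b_i\in L$ and $\sum[h_i,b_i]\in A'$, then every $b_i$ lies in $A'$.*

*(ii) If $v_i\in V(h_i)$ and $\sum v_i=0$, then $v_i\in[h_i,L_{n-1}\cap A']$ for every $i$. In particular $V(h_1)\cap P(h_2)=0$.*

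*Proof.* (i) Write $b_i=b_i'+c_ie$ with $b_i'\in R$, and put $h=\sum c_ih_i$. Replace the letters $g_{4j}$ by $f_j$ for $j\le5$. By hypothesis, every word of $\partial h$ involves some $f_j$. If $p$ is odd and $h\ne0$, then $\partial h$ is a non-zero combination of the letters $\partial g_i$. If $p=2$, then $\partial f_j=\sum_{i\in B_j}g_i^2$ contains the word $g_{4j-3}g_{4j-2}$, which occurs in no other $\partial f_k$. In both cases $h=0$, so all $b_i$ lie in $R$.

Now take the $h_i$ as letters, and suppose that some $b_i$ contains a word outside $A'$. Among all such words, for all $i$, choose one with the longest initial segment in $h_1,\dots,h_m$. Say it is the word $\mathsf w$ of $b_i$. Then $h_i\mathsf w$ occurs in no $b_jh_j$, and in no $h_jb_j$ with $j\ne i$. This contradicts the hypothesis.

(ii) Write $v_i=[h_i,b_i]+c_ih_i^n$. By (i) we have $b_i\in A'$. Setting $h_j=0$ for $j\ne i$ gives $c_i=0$. ∎

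**Lemma 1.4.** *Let $D:W\to L_n$ be linear, with $D(h)\in V(h)+V(h')$ for all distinct types $h,h'$. Then there is $b\in L_{n-1}$ such that $D(h)=[h,b]$ for all $h\in W$.*

*Proof.* We first show that $D(h)\in V(h)$ for every type $h$. Choose types $h_1,h_2,h_3$ such that $h,h_1,h_2,h_3$ are independent. Write $D(h)=v_i+v_i'$ with $v_i\in V(h)$ and $v_i'\in V(h_i)$. Lemma 1.3(ii), applied to $(v_1-v_2)+v_1'-v_2'=0$, gives
$$v_1'=[h,b]+[h_2,b'],\qquad b,b'\in L_{n-1}\cap A(h,h_1,h_2).$$
Likewise $v_1'\in A(h,h_1,h_3)$, so $v_1'\in A(h,h_1)$. Setting $h_2=0$ shows that $v_1'\in V(h)$.

Now write $D(f_j)=[f_j,b_j]+c_jf_j^n$. Subtracting $[\cdot,b_1]$ from $D$, we may assume $b_1=0$. For $j\ne k$, the condition $D(f_j+f_k)\in V(f_j+f_k)$ provides $b_{jk}\in L_{n-1}$ with
$$[f_j,b_j-b_{jk}]+[f_k,b_k-b_{jk}]\in A(f_j,f_k).$$
By Lemma 1.3(i), $b_j-b_k\in A(f_j,f_k)$. So for $j\ge2$ we have $b_j\in A(f_1,f_j)$, and the part $b$ of $b_j$ made of words involving $f_1$ does not depend on $j$. Hence $b\in L_{n-1}\cap A(f_1)$ and $b_j-b\in A(f_j)$.

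After subtracting $[\cdot,b]$, we have $D(f_j)=c_jf_j^n$ for all $j$. Let $h=f_j+f_k+f_l$ with $j,k,l$ distinct. Then $D(h)=[h,b']+c'h^n$, and $b'\in A(f_j,f_k,f_l)$ by Lemma 1.3(i). Setting $h=0$ gives $c_jf_j^n+c_kf_k^n+c_l(-f_j-f_k)^n=0$. Since $n\ge2$, we get $c_l=0$. ∎

### Local constraints

The group $G_F$ acts trivially on $A$. So for $\sigma\in G_F$, the operator $\sigma-1$ on $\Lambda$ induces a derivation $\theta(\sigma)$ of $A$ of degree $1$ which preserves $L$. The map $\theta$ is a homomorphism, that is, an element of $(F^\times/p)\otimes\operatorname{Der}$, where $\operatorname{Der}$ is the finite space of such derivations. We claim that
$$\theta=\theta_0+\sum_{0\le i<k\le r}(a_i-a_k)\otimes t_{ik},\qquad t_{0i}=[e_i,\cdot],\tag{1.1}$$
where $\theta_0\in(F^\times/p)\otimes\operatorname{Der}$ and $t_{ik}\in\operatorname{Der}$ do not depend on $a$.

Indeed, let $M\subset\mathbb A_F^{r+1}$ be the space of tuples with distinct coordinates. The action on $\Delta$ is the specialisation of an action of $\pi_1(M)$ which fixes the $e_i$. Thus $\theta$ is the specialisation of a class in $H^1(M,\mathbb F_p)\otimes\operatorname{Der}=(\mathcal O(M)^\times/p)\otimes\operatorname{Der}$. A loop along which only $a_0$ moves acts by conjugation by its image in $\Delta$, and this gives the value of $t_{0i}$.

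Let $s$ be as in Proposition 1.1, and write $s(\sigma)=\alpha(\sigma)s_0(\sigma)$. The cocycle $\alpha:G_F\to\Delta_n$ induces a homomorphism $G_F\to L_n$, that is, an element
$$c\in(F^\times/p)\otimes L_n .$$
Conjugating $s$ by a lift of $b\in L_{n-1}$ replaces $c$ by $c-\theta(b)$. Our aim is to reach $c=0$.

Let $w\nmid p$ be a prime of $F$ with uniformiser $\varpi$. Write $k=F_w$, with ring of integers $\mathcal O$, inertia group $I_k$, and residue field of order $N$. Define $\nu_w,\rho_w:k^\times/p\to\mathbb F_p$ as follows. The map $\nu_w$ is the valuation modulo $p$. The map $\rho_w$ kills $\varpi$, and on units it is the $p$-th power residue symbol, written additively. We extend both maps to tensor products.

**Lemma 1.5.** *If $a_0,\dots,a_r$ are integral at $w$ and distinct modulo $w$, then $\nu_w(c)=0$.*

*Proof.* By specialisation, $I_k$ acts trivially on $\Delta$ (cf. [Grothendieck], Exposé XIII). So $\alpha$ induces a $G_k$-equivariant homomorphism $I_k\to\Delta_n^{\rm ab}$, which factors through $\mathbb Z_p(1)$. The target is the Tate module of a jacobian with good reduction. Its Frobenius eigenvalues have absolute value $\sqrt N$, so the homomorphism is zero. ∎

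We say that $a$ has **type $I$ at $w$** if the $a_i$ are integral at $w$, the $a_j$ with $j\in\{0,\dots,r\}\setminus I$ are distinct modulo $w$, and
$$\operatorname{ord}_w(a_0-a_i)=1,\qquad\operatorname{ord}_w(a_i-a_{i'})=p\qquad(i,i'\in I,\ i\ne i').$$

**Lemma 1.6.** *Assume that $a$ has type $I$ at $w$ and that $\nu_w(\theta_0)=0$. Put $f=\sum_{i\in I}e_i$.*

*(i) We have $\nu_w(c)\in V(f)$.*

*(ii) If $\nu_w(c)=0$, or if $\rho_w(\theta)=0$ and $\rho_w(-1)=0$, then $\rho_w(c)\in P(f)$.*

*Proof.* By (1.1), $\nu_w(\theta)=[f,\cdot]$. Let $\chi:G_k\to\mathbb F_p$ be the Kummer character of $\varpi$.

(i) Put $u=t-a_i$ for some $i\in I$. Let $\mathcal P$ be the stable model of $(\mathbb P^1_k;a_1,\dots,a_r)$. Its special fibre consists of two lines meeting at a node with local equation $uu'=\varpi^p$. The points indexed by $I$ specialise to one line, the other marked points specialise to the other line, and $a_0$ specialises to the node. Let $\widetilde{\mathcal P}$ be the normalisation of $\mathcal P$ in the cover with group $\Delta\,s_0(G_k)$.

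*Step 1.* We claim that the inertia group of some closed point $z$ of $\widetilde{\mathcal P}$ contains an element $\delta s(\tau)$ with $\delta\in\Delta_{n+1}$, $\tau\in I_k$ and $\chi(\tau)\ne0$.

Let $X'/k$ be the proper curve with geometrically pro-$p$ fundamental group $\Delta_{n+1}s(G_k)$, and let $\mathcal X'$ be the normalisation of $\mathcal P$ in $X'$. Let $H_1$ be the maximal abelian pro-$p$ quotient of $\pi_1(\mathcal X'_{\mathcal O^{\rm ur}})$. By proper base change, $H_1$ can be computed on the geometric special fibre, which is a proper curve. So it is a free $\mathbb Z_p$-module, with Frobenius eigenvalues of absolute value $1$ or $\sqrt N$. Hence the equivariant homomorphism $I_k\to H_1$ induced by $s$ is zero.

If the claim were false, adjoining $\varpi^{1/p}$ would define an étale cover of $\mathcal X'$. Then $\chi|_{I_k}$ would factor through $I_k\to H_1$, which is absurd.

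*Step 2.* The point $z$ lies above the node. Suppose not, and choose $i\in I$ and $j\in\{1,\dots,r\}\setminus I$ such that neither $a_i$ nor $a_j$ specialises to the image of $z$. Near that image, $\varphi_i/\varphi_j$ is a unit times $\varpi^{-1}$ or $\varpi^{p-1}$. The element $\delta s(\tau)$ lies in $\Delta_2s_0(G_k)$, so it fixes $y_i/y_j$. Being an inertia element, it also fixes the $p$-th roots of units. Hence it fixes $\varpi^{1/p}$, a contradiction.

*Step 3.* Let $z_0$ be the specialisation of $\tilde o$. It is fixed by $s_0(G_k)$, so $z=\gamma z_0$ for some $\gamma\in\Delta$. The inertia group of $z_0$ in $\Delta$ is the image $\langle\omega\rangle$ of the pro-$p$ fundamental group $\mathbb Z_p(1)$ of the geometric open annulus at the node. In particular it commutes with $s_0(I_k)$. Near the node, $t-a_j$ is $u$ times a unit if $j\in I$, and is a unit for the other $j\ge1$. So we may assume that $\omega$ has class $f$ in $L_1$.

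Thus $\delta s(\tau)=\gamma\,\omega^\lambda s_0(\tau)\gamma^{-1}$ for some $\lambda\in\mathbb Z_p$. Equivalently,
$$\delta\alpha(\tau)=(\gamma\omega^\lambda\gamma^{-1}\omega^{-\lambda})\cdot\omega^\lambda\cdot\gamma\,({}^\tau\gamma)^{-1}.\tag{1.2}$$
The left side lies in $\Delta_n$ and has class $\chi(\tau)\nu_w(c)$. Reducing modulo $\Delta_2$ gives $p\mid\lambda$. The leading terms of the non-trivial elements of $\langle\omega\rangle$ are the non-zero multiples of the $f^{p^j}$, and these are exactly the non-zero homogeneous elements of $L\cap A(f)$. So we are done if $\gamma\in\langle\omega\rangle$.

Otherwise, choose $\gamma$ in its coset $\gamma\langle\omega\rangle$ so that $\gamma\in\Delta_m$ with $m$ maximal. Its class $b\in L_m$ is not in $A(f)$, so $[f,b]\notin A(f)$ by Lemma 1.3(i). In (1.2), the first factor lies in $\Delta_{m+2}$, and the last factor has class $-\chi(\tau)[f,b]$ in $L_{m+1}$. This class cannot cancel the leading term of $\omega^\lambda$. Therefore $m+1\ge n$ and $\omega^\lambda\in\Delta_n$, and (i) follows.

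(ii) Since $n\ge2$, the group $\Delta_n/\Delta_{n+2}$ is elementary abelian. As a Galois module it is the extension of $L_n$ by $L_{n+1}$ defined by $\theta$. The class $c$ lifts to this module, so $\theta\cup c=0$. Expand this equation in $H^2(G_k,L_{n+1})$. The Hilbert symbol vanishes on pairs of units, and $(\varpi,\varpi)=(\varpi,-1)$. Under either hypothesis, the only remaining term is a non-zero multiple of $[f,\rho_w(c)]$. We conclude by Lemma 1.3(i). ∎

### The choice of $a$

For each pair $0\le i<k\le r$, choose a prime $v_{ik}\notin\Sigma$ of $K$ which is inert in $F$ and does not divide $p\cdot r!$. We take these primes distinct. Let $S_0$ be a finite set of places of $K$ containing $\Sigma$, the $v_{ik}$, the infinite places and the primes dividing $p\cdot r!$. Put $U=\mathcal O_{F,S_0}^\times/p$. We take $S_0$ so large that $\mathcal O_{F,S_0}$ is principal and $\theta_0\in U\otimes\operatorname{Der}$. By class field theory, $U$ then injects into $\prod_{v\mid S_0}F_v^\times/p$.

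Consider all ordered bases $(h_0,\dots,h_4)$ of $W$ consisting of types, each equipped with a **label**. A label is either

* a linear form $\phi:U\to\mathbb F_p$, or
* a pair $k<l$ in $\{0,\dots,r\}$ disjoint from the type $h_0$, in which case we put $\phi=0$.

To each labelled basis we attach a **chain** $q_0,\dots,q_4$ of primes of $K$. All these primes are distinct, lie outside $S_0$, split completely in $F$, and have large norm. Let $T$ be the finite set of all of them.

For $q\in T$ we choose a prime $w(q)$ above $q$ and a generator $\pi_{w(q)}\in\mathcal O_{F,S_0}$ of it. We put $\pi_{\sigma w(q)}=\sigma\pi_{w(q)}$ for $\sigma\in\Gamma$. At every $w\mid q$ we use the uniformiser
$$\varpi_q=\prod_{w'\mid q}\pi_{w'}\in K .$$

The primes are chosen one at a time, those of each chain in order. By Chebotarev's theorem for ray class fields, we can prescribe the class of the new element $\pi_{w(q)}$ modulo $p$-th powers at the places above $S_0$, as well as its residue symbols at all earlier primes. We require the following.

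(a) For $j\ge1$, the element $\pi_{w(q_j)}$ is a $p$-th power at all places above $S_0$. Its residue symbol is non-zero at $w(q_{j-1})$, and zero at all other earlier primes of $F$.

(b) The element $\pi_{w(q_0)}$ has zero residue symbol at all earlier primes, and $\rho_{w(q_0)}|_U=\phi$.

The last condition can be met by Hilbert reciprocity, because the local Hilbert pairings are perfect and $U$ injects into $\prod_{v\mid S_0}F_v^\times/p$.

Let $w=\sigma w(q_j)$ with $j\ge1$. Conjugation by $\Gamma$ and Hilbert reciprocity give the following two facts.

(c) The map $\rho_w$ vanishes on $U$.

(d) For $w'$ above $T\setminus\{q_j\}$, we have $\rho_w(\pi_{w'})\ne0$ if and only if $w'=\sigma w(q_{j\pm1})$, with $q_{j\pm1}$ in the same chain.

Let $S_1$ be the set of finite places in $S_0\cup T$. For each $v\in S_1$ we now choose a local tuple $a^{(v)}\in K_v^{r+1}$ with distinct coordinates.

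At $q=q_j$ we take a tuple of type $I=h_j$. If $j=0$ and the label is a linear form, we ask nothing more. In the other cases $-1$ is a $p$-th power in $K_q$, and we proceed as follows, with $w=w(q)$.

* Choose the $a_m$ with $m\notin I$ integral and distinct modulo $q$, such that $\rho_w$ vanishes on all their differences. There is one exception: if $j=0$ and the label is $(k,l)$, we require $\rho_w(a_k-a_l)=1$.
* For $i\in I$, put $a_i=a_0-\varpi_q+\varpi_q^pd_i$, where the $d_i$ are integral and their differences are units and $p$-th powers.

The $a_m$ and $d_i$ can be found one by one, by Weil's bound for character sums, since $q$ has large norm.

At $v\in\Sigma$ we take $a^{(v)}\in\Omega_v$. At $v_{ik}$ we make all differences units except $a_i-a_k$, whose valuation $m_{ik}\ge1$ will be specified below. At the remaining places of $S_1$ the choice is arbitrary.

We use the following consequence of the Green–Tao–Ziegler theorem (cf. [Harpaz-Skorobogatov-Wittenberg], Proposition 1.2, for $K=\mathbb Q$, and [Kai], Proposition 13.2, in general).

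**Fact 1.7.** *Let $\epsilon_1,\dots,\epsilon_m\in\mathcal O_{K,S_1}$ be distinct. There exist $\lambda,\mu\in\mathcal O_{K,S_1}$, with $(\lambda,\mu)$ arbitrarily close to $(0,1)$ at every $v\in S_1$, such that the $\lambda-\epsilon_j\mu$ are totally positive and generate distinct non-zero prime ideals of $\mathcal O_{K,S_1}$.*

By strong approximation, choose $(\beta_i)\in\mathcal O_{K,S_1}^{r+1}$ close to all the $a^{(v)}$, such that the elements $\epsilon_{ik}=-(\beta_i-\beta_k)/(i-k)$ are distinct. Apply Fact 1.7, and put $a_i=i\lambda+\beta_i\mu$. Then $a$ satisfies the local conditions above, which are open. Moreover
$$a_i-a_k=(i-k)(\lambda-\epsilon_{ik}\mu)$$
generates a prime $\mathfrak p_{ik}$ of $\mathcal O_{K,S_1}$, and these primes are distinct.

Apply Artin reciprocity to the totally positive element $(a_i-a_k)/(i-k)$. It shows that the Frobenius of $\mathfrak p_{ik}$ in $\Gamma$ is determined by the $a^{(v)}$. Increasing $m_{ik}$ by one multiplies this Frobenius by a generator of $\Gamma$, and does not change those of the other pairs. We can therefore fix the $m_{ik}$ in advance so that **every $\mathfrak p_{ik}$ is inert in $F$**.

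### Proof of Proposition 1.1

By Lemma 1.5, and because the $\mathfrak p_{ik}$ are inert, there is a unique expression
$$c=c_0+\sum_{w\mid T}\pi_w\otimes c_w+\sum_{i<k}(a_i-a_k)\otimes u_{ik},$$
with $c_0\in U\otimes L_n$ and $c_w,u_{ik}\in L_n$. We put $u_{ki}=u_{ik}$. Define a linear map $D:W\to L_n$ by $D(f_j)=\sum_{i\in B_j}u_{0i}$. If $w\mid T$ has type $h$, then
$$\nu_w(c)=c_w+D(h).$$

Fix a chain. Write $V_j=V(h_j)$ and $P_j=P(h_j)$, and let $Z_j$ be the span of the $\nu_w(c)$ with $w\mid q_j$. By Lemma 1.6(i), $Z_j\subset V_j$.

Let $w=\sigma w(q_j)$ with $j\ge1$, and put $w_\pm=\sigma w(q_{j\pm1})$. The map $\rho_w$ kills $U$ and all the $a_i-a_k$, so it kills $\theta$ and $-1$. Lemma 1.6(ii) gives
$$\sum_{w'\mid T}\rho_w(\pi_{w'})\,c_{w'}\in P_j .$$
We have $\sum_{w'\mid q_j}\rho_w(\pi_{w'})=\rho_w(\varpi_{q_j})=0$, so the terms with $w'\mid q_j$ add up to an element of $Z_j$. By (d), we obtain
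$$\kappa_-\big(\nu_{w_-}(c)-D(h_{j-1})\big)+\kappa_+\big(\nu_{w_+}(c)-D(h_{j+1})\big)\in Z_j+P_j,\tag{1.3}$$
where $\kappa_\pm\in\mathbb F_p^\times$, and the second term is absent if $j=4$.

*Step 1: we may assume $D=0$.* For $j=4$, relation (1.3) gives $D(h_3)\in V(h_3)+V(h_4)$. Every pair of distinct types occurs as $(h_3,h_4)$. By Lemma 1.4, $D=[\cdot,b]$ for some $b\in L_{n-1}$. Conjugate $s$ by a lift of $b$. By (1.1), the new section has $D=0$, and everything above applies to it.

*Step 2: all $c_w$ vanish.* Put $Z_5=0$. As $\sigma$ varies, (1.3) gives
$$Z_{j\pm1}\subset Z_{j\mp1}+Z_j+P_j\qquad(1\le j\le4).$$
In particular $Z_2\subset(V_0+V_1)\cap(V_3+V_4)$. By Lemma 1.3(ii), an element of $Z_2$ lies in $[h_2,A(h_0,h_1,h_2)]$ and also in $A(h_2,h_3,h_4)$. It therefore lies in $A(h_2)$, and setting $h_0=h_1=0$ shows that it is zero. In the same way, $Z_3\subset(V_1+V_2)\cap V_4$ gives $Z_3=0$. We then find successively
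$$Z_4\subset V_4\cap P_3=0,\qquad Z_1\subset V_1\cap P_2=0,\qquad Z_0\subset V_0\cap P_1=0 .$$
Thus $c_w=\nu_w(c)=0$ for all $w\mid T$.

*Step 3: $c=0$.* Lemma 1.6(ii) now applies at $w=w(q_0)$ for every chain, and gives $\rho_w(c)\in P(h_0)$.

For a label $(k,l)$ with $k\ge1$, we have $\rho_w(c)=u_{kl}$. There are two different blocks avoiding $k$ and $l$, and the corresponding spaces $P(h_0)$ meet in $0$. Hence $u_{kl}=0$.

For a label $(0,l)$ and $h_0=I$, we have $\rho_w(c)=u_{0l}+\sum_{i\in I}u_{il}=u_{0l}$. So $u_{0l}=0$ for the same reason.

Finally, for a label $\phi$ we now have $\rho_w(c)=\phi(c_0)$. Varying $h_0$ gives $\phi(c_0)=0$ for every $\phi$, so $c_0=0$.

Hence $c=0$. Proposition 1.1 and Theorem A are proved. ∎

## §2. Proof of Theorem C

Two points which differ by a torsion class of order prime to $\ell$ define the same geometrically abelian pro-$\ell$ section. This fact is used in [Saïdi], §2, and torsion differences play a related role in [Creutz-Viray-Voloch]. We apply it to Galois conjugate points, with different points for different primes $\ell$.

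**Lemma 2.1.** *Let $X$ be a proper hyperbolic curve over a field $k$ of characteristic $0$. Suppose that for every prime $\ell$ there are a finite Galois extension $k_\ell/k$ of degree prime to $\ell$, and a point $x_\ell\in X(k_\ell)$ whose conjugates differ by torsion classes of order prime to $\ell$. Then the geometrically metabelian fundamental group of $X$ has a section.*

*Proof.* Let $T_\ell$ be the $\ell$-adic Tate module of the jacobian. The geometrically abelian fundamental group is the fibre product, over $G_k$, of extensions of $G_k$ by the $T_\ell$. The $\ell$-th extension splits over $k_\ell$, hence over $k$, because $\ell\nmid[k_\ell:k]$. For the same reason, its classes of sections over $k$ are the $\operatorname{Gal}(k_\ell/k)$-invariant classes over $k_\ell$.

The sections attached to two conjugates of $x_\ell$ differ by the Kummer class of their difference in $H^1(G_{k_\ell},T_\ell)$, which is zero. So the class of $x_\ell$ descends to a section $s_\ell$ over $k$. Together, the $s_\ell$ form a geometrically abelian section $s$.

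Pulling back the geometrically metabelian group along $s$ gives an extension of $G_k$ by an abelian profinite group $H=\prod H_\ell$. It suffices to split each of the quotients
$$1\to H_\ell\to E_\ell\to G_k\to1 .$$
Let $G_\ell\subset G_{k_\ell}$ be a Sylow $\ell$-subgroup of $G_k$. Since $H^1(G_\ell,T_{\ell'})=0$ for $\ell'\ne\ell$, the restriction of $s$ to $G_\ell$ is conjugate to the section attached to $x_\ell$. That section lifts to the full fundamental group. So $E_\ell$ contains a closed subgroup $C$ which maps isomorphically onto $G_\ell$.

We conclude by Gaschütz's averaging argument. The fibres of $E_\ell/C\to G_k/G_\ell$ are $H_\ell$-torsors, and this map of profinite spaces has continuous sections. Two of them differ by a continuous function $G_k/G_\ell\to H_\ell$. Call them equivalent if this function has integral zero for the invariant $\mathbb Z_\ell$-valued measure of mass $1$ on $G_k/G_\ell$. This measure exists because the index is prime to $\ell$. The group $E_\ell$ acts continuously on the equivalence classes, and $H_\ell$ acts simply transitively on them. The stabiliser of a class is a closed complement to $H_\ell$. ∎

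Now let $k$ be as in Theorem C. Choose a cyclic cubic extension and a quadratic extension of $k$, defined by monic polynomials $P$ and $Q$, and a finite place $v$ at which $P$ and $Q$ are integral with irreducible reductions. For a local field we take the unramified extensions. For a number field, $v$ exists by Chebotarev's theorem. Choose $d\in k$ with $\operatorname{ord}_v(d)=-1$, and put
$$\phi(u)=\frac{u^8}{P(u)^2Q(u)},\qquad\psi(w)=d\,\frac{Q(w)^3P(w)}{w^9}.$$
These functions have coprime degrees $8$ and $9$, so the curve $\phi(u)=\psi(w)$ is geometrically irreducible. Let $X$ be its smooth proper model. On $X$, the function $u$ has degree $9$ and the function $w$ has degree $8$.

For $u,w\in\mathbb P^1(k_v)$ we have $\operatorname{ord}_v\phi(u)\ge0>\operatorname{ord}_v\psi(w)$. Hence $X(k)=\emptyset$.

Let $u_i$ be a root of $P$. The function $\phi$ has a double pole at $u_i$, and $\psi$ has a pole of order $9$ at $0$. So $X$ has a single point above $(u_i,0)$, and $u-u_i$ vanishes there to order $9$. These three points are conjugate, are defined over the cubic extension, and their differences are killed by $9$. They satisfy the hypothesis of Lemma 2.1 for every $\ell\ne3$.

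Likewise, if $w_j$ is a root of $Q$, then $X$ has a single point above $(0,w_j)$, and $w-w_j$ vanishes there to order $8$. These two points are conjugate, are defined over the quadratic extension, and their difference is killed by $8$. They satisfy the hypothesis for $\ell=3$.

Finally, $X$ has closed points of degrees $2$ and $3$ but no rational point, so its genus is at least $2$ by Riemann–Roch. Lemma 2.1 now proves Theorem C. ∎
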